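\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\lk}{{\rm lk}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Symplectic monodromy and smooth fillings]
{Symplectic monodromy and smooth fillings of families of
holomorphic symplectic manifolds}
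\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polarized family of irreducible holomorphic symplectic manifolds is a
symplectic fibration, with respect to K\"ahler forms in the class of the
polarization. We prove that such a family over a punctured disk extends to a
smooth polarized family over the disk, if and only if its monodromy is
symplectically isotopic to the identity. The criterion holds in every
dimension, for every deformation type, and over bases of any dimension.

The monodromy diffeomorphism cannot provide such a criterion. If a singular
projective variety $Y$ is a birational contraction of an irreducible
holomorphic symplectic manifold, then its smoothings become differentiably
trivial on the modular Galois cover of Namikawa and Markman. We prove that the
symplectic monodromy of every projective one-parameter smoothing of $Y$ has
infinite order, and that it determines the modular Galois group.

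Both results follow from a calculation of the abelianization of the
symplectic monodromy group of the moduli space of marked polarized manifolds.
\end{abstract}

\maketitle
\tableofcontents

%**********************************************************
\section{Introduction}
%**********************************************************
Let $X$ be an {\em irreducible holomorphic symplectic manifold} of dimension
$2n$. Thus $X$ is compact, K\"ahler and simply connected, and its holomorphic
two-forms are the multiples of a single non-degenerate one. We denote the
Beauville--Bogomolov pairing on $H^2(X,\ZZ)$ by $(a,b)$ and set
$q(a):=(a,a)$ \cite{huybrechts}.
Assume that $X$ is projective, and let $\pi:X\rightarrow Y$ be a birational
morphism onto a normal projective variety. The deformations of $X$ and $Y$
are related by the following theorem of Namikawa and Markman.

\begin{thm}
\label{thm-NM}
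(\cite{namikawa}, Theorem 2.2, and \cite{markman-galois}, Lemma 1.2,
Theorem 1.4, and section 4)
The Kuranishi spaces $Def(X)$ and $Def(Y)$ are smooth and have equal
dimensions. The morphism $\pi$ deforms to a morphism of the two Kuranishi
families, which lies over a finite branched Galois cover
$f:Def(X)\rightarrow Def(Y)$. The Galois group $G$ acts faithfully on
$H^2(X,\ZZ)$, compatibly with the period map, and is generated by the
reflections in the classes of the exceptional prime divisors of $\pi$.
It is a product of non-trivial Weyl groups, one for each codimension $2$
component of the singular locus of $Y$.
\end{thm}

Every one-parameter smoothing of $Y$ thus acquires a simultaneous resolution
after a finite base change. Its smooth fibers then form a differentiably
trivial bundle, which retains no trace of the singularities of $Y$.
More generally, Koll\'ar, Laza, Sacc\`a, and Voisin proved that a projective
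degeneration with finite monodromy on $H^2$ can be filled by a smooth fiber,
after a base change and birational modifications \cite{KLSV}. The given
polarization is lost in this process. We show that the obstruction to keeping
it is exactly the symplectic monodromy.

A {\em polarized family} over a connected complex manifold $U$ is a proper
holomorphic submersion $\psi:\X\rightarrow U$, whose fibers are irreducible
holomorphic symplectic manifolds, together with a section $h$ of
$R^2\psi_*\ZZ$, which is an ample class on every fiber. Choose K\"ahler forms
$\omega_t$ of class $h$ on the fibers $X_t$, depending smoothly on $t$.
Moser's theorem makes $\psi$ a locally trivial symplectic fibration, and we
get the {\em symplectic monodromy}
\[
\rho \ : \ \pi_1(U,t) \ \longrightarrow \ \pi_0\Symp(X_t,\omega_t).
\]
It does not depend on the forms $\omega_t$, as these are chosen from a convex
set. The word symplectomorphism will always refer to a real symplectic form.

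\begin{thm}
\label{thm-filling}
Let $S$ be a connected complex manifold and $U\subset S$ the complement of a
proper closed analytic subset. A polarized family over $U$ extends to a
polarized family over $S$, if and only if its symplectic monodromy factors
through $\pi_1(S)$.
\end{thm}

In particular, a polarized family over a punctured disk extends over the
disk, if and only if its monodromy is symplectically isotopic to the
identity. It extends after a finite base change, if and only if its monodromy
has finite order in $\pi_0\Symp$. Theorem \ref{thm-filling} is a symplectic
analogue of the N\'eron--Ogg--Shafarevich criterion. We make no assumption on
the deformation type or on $b_2(X)$.

When the limit is singular, the symplectic monodromy also records the
structure found in Theorem \ref{thm-NM}.

\begin{thm}
\label{thm-galois}
Let $\pi:X\rightarrow Y$ and $G$ be as in Theorem \ref{thm-NM}, and assume
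that $Y$ is singular. Let $\Y\rightarrow \Delta$ be a flat proper family over
a small disk, endowed with a relatively ample line bundle, whose central
fiber is $Y$ and whose other fibers are smooth. Let $\phi$ be its symplectic
monodromy.
\begin{enumerate}
\item
\label{item-smooth}
$\phi^{|G|}$ is smoothly isotopic to the identity.
\item
\label{item-infinite}
No non-zero power of $\phi$ is symplectically isotopic to the identity.
\item
\label{item-determines}
$\phi$ determines $G$. If $Y'$, $G'$, $\phi'$ are data of the same kind, and
a symplectomorphism $g$ between smooth fibers conjugates $\phi$ to $\phi'$,
up to symplectic isotopy, then $g$ conjugates $G$ to $G'$, as groups acting
on the second cohomology of these fibers.
\end{enumerate}
\end{thm}

Both theorems are consequences of a global statement. Fix a connected
component of the moduli space of marked pairs and a class $h$ with $q(h)>0$.
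The marked pairs on which $h$ is ample are parametrized by an open subset
$D^\circ$ of a bounded symmetric domain $D$. The complement of $D^\circ$ is a
locally finite union of hyperplane sections, which we call {\em walls}, and
$D^\circ$ carries a universal polarized family (section \ref{sec-period}).
The linking numbers with the walls identify $H_1(D^\circ,\ZZ)$ with the free
abelian group on the set of walls.

\begin{thm}
\label{thm-global}
Let $\rho:\pi_1(D^\circ)\rightarrow \pi_0\Symp(X,\omega)$ be the symplectic
monodromy of the universal family.
\begin{enumerate}
\item
Every element in the image of $\rho$ is smoothly isotopic to the identity.
\item
The kernel of $\rho$ is contained in the commutator subgroup of
$\pi_1(D^\circ)$. Equivalently, the abelianization of the image of $\rho$ is
the free abelian group on the set of walls.
\item
If there is at least one wall, then this abelianization has infinite rank.
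\end{enumerate}
\end{thm}

Walls exist, for example, for every polarization of every manifold of
$K3^{[n]}$-type (section \ref{sec-hilbert}).

The closest earlier results concern surfaces. Kronheimer used simultaneous
resolutions to construct non-trivial families of symplectic forms
\cite{kronheimer}. Seidel proved that squared Dehn twists are often
symplectically non-trivial, and observed that they are {\em fragile}: they
become trivial once the class of the symplectic form is perturbed
\cite{seidel-lectures}. Sheridan and Smith found $K3$ surfaces with
infinitely generated symplectic Torelli groups, using mirror symmetry
\cite{sheridan-smith}. Smirnov compared the two sides of an Atiyah flop by
means of family Seiberg--Witten invariants \cite{smirnov-flops}. He used
these invariants to detect the linking numbers above modulo $2$ for $K3$
surfaces \cite{smirnov-K3}. We borrow from these works the idea of comparing
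two simultaneous resolutions. Obstructions of a different nature to smooth
fillings of Calabi--Yau families are obtained from analytic torsion in
\cite{eriksson-freixas}.

Gauge theory is not available for $n>1$. The singularities of $Y$ need not be
isolated, and they are not classified. We use instead the top intersection
form on the second cohomology of a bundle over $S^2$ with fiber $X$. Quantum
cohomology shows that this form is divisible by $q^n$, if the bundle is
symplectic (Proposition \ref{prop-hamiltonian}). The semi-smallness of
symplectic resolutions shows that it is {\em not} divisible by $q^n$, if the
bundle is glued from the two sides of a flop (Proposition \ref{prop-flop}).
Neither argument needs a local model of the singularity.

We do not prove that $\rho$ is injective. Our invariant, unlike Smirnov's, is
defined only on a normal subgroup of the symplectic Torelli group, so we make
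no claim about finite generation of the whole Torelli group.

Section \ref{sec-hamiltonian} treats symplectic fibrations over the sphere.
In section \ref{sec-fragile} we derive from it an additive invariant of
fragile symplectomorphisms. The invariant is calculated for loops in
$D^\circ$ in section \ref{sec-walls}, where Theorem \ref{thm-global} is
proven. Theorems \ref{thm-filling} and \ref{thm-galois} are proven in
sections \ref{sec-filling} and \ref{sec-galois}. Section \ref{sec-examples}
contains examples.

%**********************************************************
\section{Symplectic fibrations over the sphere}
\label{sec-hamiltonian}
%**********************************************************
In this section and the next, $X$ is an irreducible holomorphic symplectic
manifold of dimension $2n$, $\omega$ is a K\"ahler form on $X$, and
$H:=H^2(X,\RR)$. We need two properties of the cohomology ring
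\cite{bogomolov,huybrechts}. There is a constant $c>0$, such that
\begin{equation}
\label{eq-fujiki}
\int_X a^{2n} \ = \ c\,q(a)^n \qquad \mbox{for all } a\in H,
\end{equation}
and
\begin{equation}
\label{eq-isotropic}
a^{n+1} \ = \ 0 \qquad \mbox{for all } a\in H_\CC \mbox{ with } q(a)=0.
\end{equation}
Set
\[
\Q \ := \ \Sym^{2n+1}(H^*)\,/\,q^n\cdot H^*.
\]
This is the real vector space of homogeneous polynomials of degree $2n+1$ on
$H$, modulo those divisible by $q^n$.

Let $B$ be a connected finite complex of dimension $2$, and $P\rightarrow B$
a fiber bundle with fiber $X$ and trivial monodromy on $H$. We have an exact
sequence
\[
0\rightarrow H^2(B,\RR)\rightarrow H^2(P,\RR)\rightarrow H\rightarrow 0,
\]
since $H^1(X,\RR)$ and $H^3(B,\RR)$ vanish. Choose a linear splitting
$a\mapsto \tilde{a}$. The fiber integral of $\tilde{a}^{2n+1}$ is a
polynomial in $a$ with values in $H^2(B,\RR)$. Changing the splitting by a
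linear map $\ell:H\rightarrow H^2(B,\RR)$ adds $(2n+1)c\,q(a)^n\ell(a)$ to
this polynomial, by (\ref{eq-fujiki}). We thus get a well defined class
\[
\kappa(P) \ \in \ H^2(B,\Q),
\]
which is compatible with pull-back. If $B$ is an oriented sphere, we regard
$\kappa(P)$ as an element of $\Q$. It is then represented by the polynomial
$\int_P\tilde{a}^{2n+1}$.

\begin{prop}
\label{prop-hamiltonian}
Let $\omega'$ be a symplectic form on $X$, which is joined to $\omega$ by a
path of symplectic forms. If $P\rightarrow S^2$ is a fiber bundle with
structure group $\Symp(X,\omega')$, then $\kappa(P)=0$.
\end{prop}

McDuff proved that the cohomology ring of a Hamiltonian fibration $P$ over
$S^2$ is that of a product, provided that the Gromov--Witten invariants
{\em of $P$} vanish in all non-zero fiber classes (\cite{mcduff}, Theorem
1.2). We only know such a vanishing for $X$. We use instead a commutation
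relation, which is a first order form of the one satisfied by shift operators
\cite{iritani}.

\begin{proof}
\underline{Step 1:} (Gromov--Witten invariants).
The form $\omega'$ is deformation equivalent to a Ricci-flat K\"ahler form.
The latter is joined to its negative in the sphere of K\"ahler forms of the
hyperk\"ahler metric. A class $\beta\neq 0$ with a non-zero Gromov--Witten
invariant would have positive area for both. So all Gromov--Witten invariants
of $(X,\omega')$ in non-zero classes vanish.

The fibration $P$ is Hamiltonian, since $S^2$ and $X$ are simply connected.
Choose a compatible symplectic form $\Omega$ on $P$. Let
$i:X\hookrightarrow P$ be the inclusion of a fiber and $u\in H^2(P,\ZZ)$ its
class. We work with cohomology of even degree and complex coefficients, and
denote cup product with a class by the class itself. Then
\[
u=i_*i^*, \qquad i^*i_*=0, \qquad \ker(i^*)={\rm im}(i_*),
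\]
the last by the Wang sequence. Given $0\neq\beta\in H_2(P,\ZZ)$, define an
endomorphism $T_\beta$ of the cohomology of $P$ by
$\int_PT_\beta(v)w=\langle v,w\rangle_\beta$, the genus zero two-point
invariant. We use the following facts from \cite{mcduff}.

(a) Quantum multiplication by $v\in H^2(P)$ is the operator
$v+\sum_\beta v(\beta)T_\beta e^\beta$, by the divisor axiom. Any two such
operators commute, by associativity.

(b) $T_\beta=0$, unless $\Omega(\beta)>0$ and $u(\beta)\geq 0$. The second
inequality holds, since the projection to $S^2$ can be made
pseudo-holomorphic. Only finitely many $\beta$ of bounded area have
$T_\beta\neq 0$.

(c) If $u(\beta)=0$, then $T_\beta i_*=0$ and $i^*T_\beta=0$. Indeed, a
three-point invariant of $P$ in a fiber class, with one insertion in the image
of $i_*$, is equal to the corresponding invariant of $X$ (\cite{mcduff},
Proposition 1.6).

(d) Let $\KK$ be the Novikov field of series $\sum c_kz^{\lambda_k}$, with
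$c_k\in\CC$ and real exponents $\lambda_k\rightarrow\infty$. Given a class
$\sigma$ with $u(\sigma)=1$, set $\Psi_\sigma:=i^*T_\sigma i_*$. Then the
Seidel operator
\[
\Psi \ := \ \sum_{u(\sigma)=1}z^{\Omega(\sigma)}\Psi_\sigma
\]
is invertible on the cohomology of $X$ with coefficients in $\KK$
(\cite{seidel-pi1}, and \cite{mcduff}, Corollary 2.6).

\underline{Step 2:} (A commutation relation).
Fix $a\in H_\CC$ and a lift $\tilde{a}\in H^2(P,\CC)$. In the rest of the
proof $\sigma$ denotes a class with $u(\sigma)=1$, and $\beta$ a non-zero
class with $u(\beta)=0$. The coefficient of $e^\sigma$ in the commutator of
the quantum multiplications by $\tilde{a}$ and $u$ vanishes. By (b), this
reads
\[
[\tilde{a},T_\sigma]+\sum_\beta\tilde{a}(\beta)[T_\beta,T_{\sigma-\beta}]
+\tilde{a}(\sigma)[T_\sigma,u] \ = \ 0.
\]
Compose on the right with $i_*$ and use (c). We get
\begin{equation}
\label{eq-commutation}
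\tilde{a}\,T_\sigma i_*+\sum_\beta\tilde{a}(\beta)T_\beta T_{\sigma-\beta}i_*
\ = \ T_\sigma i_*\,a+\tilde{a}(\sigma)\,i_*\Psi_\sigma.
\end{equation}
Composing (\ref{eq-commutation}) on the left with $i^*$ yields
$a\Psi_\sigma=\Psi_\sigma a$. Set
\begin{align*}
M &:= \tilde{a}+\sum_\beta z^{\Omega(\beta)}\tilde{a}(\beta)T_\beta,
\\
j &:= \sum_\sigma z^{\Omega(\sigma)}T_\sigma i_*,
\qquad
\Psi' := \sum_\sigma z^{\Omega(\sigma)}\tilde{a}(\sigma)\Psi_\sigma.
\end{align*}
Then $Mi_*=i_*a$, by (c), and $Mj=ja+i_*\Psi'$, by (\ref{eq-commutation}).
As $\Psi'$ commutes with $a$, induction gives
\begin{equation}
\label{eq-powers}
M^ki_*=i_*a^k \qquad \mbox{and} \qquad M^kj=ja^k+k\,i_*\Psi'a^{k-1}.
\end{equation}

\underline{Step 3:}
Assume that $q(a)=0$. Then $M^{n+2}$ annihilates the images of $i_*$ and $j$,
by (\ref{eq-isotropic}) and (\ref{eq-powers}). These images span the even
cohomology of $P$ over $\KK$, since $i^*j=\Psi$ is invertible and
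$\ker(i^*)={\rm im}(i_*)$. Hence $M^{n+2}=0$. The operator $M-\tilde{a}$
involves only positive powers of $z$. Taking the coefficient of $z^0$ we get
\[
\tilde{a}^{n+2} \ = \ 0.
\]
Consequently, $\int_P\tilde{a}^{2n+1-k}\tilde{b}^k=0$, for all $b\in H_\CC$
and all $k\leq n-1$. The polynomial $\int_P\tilde{a}^{2n+1}$ thus vanishes to
order at least $n$ along the quadric $q=0$. The polynomial $q$ is irreducible,
being of rank at least $3$. So $q^n$ divides $\int_P\tilde{a}^{2n+1}$.
\end{proof}

%**********************************************************
\section{An invariant of fragile symplectomorphisms}
\label{sec-fragile}
%**********************************************************
Let $\phi$ be a symplectomorphism of $(X,\omega)$ acting trivially on $H$.
Its mapping torus $E_\phi\rightarrow S^1$ carries symplectic forms $\omega_t$
on the fibers. The second cohomology of each fiber is identified with $H$.
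Symplectically isotopic maps give isomorphic fibrations.

\begin{defi}
\label{def-filling}
Let $a\in H$. An {\em $a$-filling} of $\phi$ is a smooth fiber bundle $F$
over the closed disk, with boundary $E_\phi$, which has the following
property. For all sufficiently small $s>0$ there is a smooth family of
symplectic forms $\omega^s_t$ of class $[\omega]+sa$ on the fibers of $F$,
and over $S^1$ these converge uniformly to $\omega_t$ as $s\rightarrow 0$.
\end{defi}

Given two bundles $F$ and $F'$ over the disk with boundary $E_\phi$, glue them
to a bundle over the sphere, oriented by the base of $F$. Denote its
invariant by $\kappa(F,F')\in\Q$. Three such bundles glue to a bundle over
the union of three disks with a common boundary. Evaluating $\kappa$ on the
three spheres in that union we get
\begin{equation}
\label{eq-cocycle}
\kappa(F,F')+\kappa(F',F'') \ = \ \kappa(F,F'').
\end{equation}

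\begin{lem}
\label{lem-two-fillings}
If $F$ and $F'$ are $a$-fillings of $\phi$, for the same class $a$, then
$\kappa(F,F')=0$.
\end{lem}

\begin{proof}
Insert a collar $E_\phi\times[0,1]$ between $F$ and $F'$, and interpolate
linearly on it between the two families of forms of class $[\omega]+sa$. For
small $s$ the interpolating forms are uniformly close to $\omega_t$, hence
symplectic. After reparametrizing the base near the ends of the collar, we
obtain a smooth family of cohomologous symplectic forms over $S^2$. Moser's
theorem reduces the structure group to $\Symp(X,\omega')$, where $\omega'$ is
a closed form uniformly close to $\omega$. The segment from $\omega$ to
$\omega'$ consists of symplectic forms, so Proposition \ref{prop-hamiltonian}
applies.
\end{proof}

\begin{defi}
We call $\phi$ {\em fragile}, if it acts trivially on $H$ and admits an
$a$-filling $F_a$ for every $a$ outside a finite union of hyperplanes of $H$.
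In that case we set
\[
K_\phi(a,b) \ := \ \kappa(F_a,F_b) \ \in \ \Q.
\]
\end{defi}

The term is adapted from \cite{seidel-lectures}. A fragile symplectomorphism
is smoothly isotopic to the identity, since its mapping torus extends over the
disk. The value $K_\phi(a,b)$ is independent of the fillings, by Lemma
\ref{lem-two-fillings} and (\ref{eq-cocycle}). We identify two such functions,
if they agree whenever $a$ and $b$ avoid some finite union of hyperplanes.

\begin{lem}
\label{lem-homomorphism}
The fragile classes form a normal subgroup of $\pi_0\Symp(X,\omega)$, and
$\phi\mapsto K_\phi$ is a homomorphism on this subgroup. Fragility and $K$
are preserved under conjugation by a symplectomorphism between two such
manifolds, their second cohomologies being identified by the induced map.
\end{lem}

\begin{proof}
A symplectomorphism preserves $q$ up to a scalar, by (\ref{eq-fujiki}). All
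our definitions are thus invariant under it, which proves the last sentence.

The product bundle is an $a$-filling of the identity, for every $a$. A filling
of $\phi$ becomes one of $\phi^{-1}$ upon reflecting the disk. Let $\phi_1$
and $\phi_2$ be fragile. There is a symplectic fibration $R$ over a disk with
two holes, whose outer boundary is $E_{\phi_1\phi_2}$ and whose inner
boundaries are $E_{\phi_1}$ and $E_{\phi_2}$. Choose a smooth family
$\alpha_t$ of closed forms of class $a$ on the fibers of $R$. The forms
$\omega_t+s\alpha_t$ are symplectic for small $s$. Glue $a$-fillings $F^1_a$
and $F^2_a$ into the holes, interpolating on collars as in Lemma
\ref{lem-two-fillings}. We get an $a$-filling of $\phi_1\phi_2$.

Finally, attach all four of $F^1_a$, $F^2_a$, $F^1_b$, $F^2_b$ to $R$. The
base of the resulting bundle is a $2$-complex. In its homology, the sphere
which defines $K_{\phi_1\phi_2}(a,b)$ is the sum of the spheres which define
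$K_{\phi_1}(a,b)$ and $K_{\phi_2}(a,b)$. So $K$ is additive.
\end{proof}

%**********************************************************
\section{Walls and flops}
\label{sec-walls}
%**********************************************************
This section contains the calculation of $K$ on the image of
$\pi_1(D^\circ)$, and the proof of Theorem \ref{thm-global}.

\subsection{The polarized period domain}
\label{sec-period}
Fix a lattice $\Lambda$ and a connected component $\fM$ of the moduli space
of $\Lambda$-marked irreducible holomorphic symplectic manifolds. We use the
marking to identify second cohomology with $\Lambda$, and omit it from the
notation. The period map from $\fM$ to
\[
\{p\in\PP(\Lambda_\CC) \ : \ (p,p)=0, \ (p,\bar{p})>0\}
\]
is a surjective local isomorphism \cite{huybrechts}. Fix $h\in\Lambda$ with
$q(h)>0$. The periods orthogonal to $h$ form two copies of a bounded
symmetric domain. Let $D$ be the copy over which $h$ belongs to the positive
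cone. Let $\fM_h\subset\fM$ be the locus where $h$ is an ample class.
We collect the results we need.

\begin{prop}
\label{prop-moduli}
\hspace{1ex}
\begin{enumerate}
\item
\label{item-universal}
(\cite{markman-universal}, Theorem 1.1)
There is a marked family $\U\rightarrow\fM$, with the following properties.
The finite groups $\Aut_0$, of automorphisms of the fibers acting trivially on
$H^2$, form a trivial local system. Every marked family with classifying map
$c$ is the twist of $c^*\U$ by an $\Aut_0$-torsor.
\item
\label{item-torelli}
(\cite{verbitsky}, and \cite{markman-survey}, Theorem 1.3)
Two points of $\fM$ coincide, if they have the same period and a K\"ahler
class in common.
\item
\label{item-open}
(\cite{markman-survey}, Theorem 1.10)
The period map embeds $\fM_h$ as an open subset $D^\circ$ of $D$, whose
complement is a proper closed analytic subset.
\item
\label{item-MBM}
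(\cite{AV-rational}, Theorems 1.17 and 1.19, and \cite{AV-teichmuller})
The complement $D\setminus D^\circ$ is the union of the hypersurfaces
$D_\delta:=D\cap\delta^\perp$, as $\delta$ runs through the MBM classes of
$\fM$ orthogonal to $h$.
\end{enumerate}
\end{prop}

The MBM classes form a monodromy invariant set of vectors of negative square
in $\Lambda$. It contains the classes of prime exceptional divisors. We will
need nothing else about them. The {\em walls} are the hypersurfaces
$D_\delta$ in part (\ref{item-MBM}), and we fix one vector $\delta$ for each.
They are the irreducible components of the analytic set $D\setminus D^\circ$,
so they form a locally finite family. As $D$ is contractible,
$\pi_1(D^\circ)$ is generated by meridians of the walls, and
$H_1(D^\circ,\ZZ)$ is the free abelian group on the walls. We denote by
$\lk(\gamma,\delta)$ the linking number of a loop $\gamma$ with $D_\delta$.
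The {\em universal family} over $D^\circ$ is the restriction of $\U$ to
$\fM_h$.

\begin{lem}
\label{lem-nef}
If $X\in\fM$ has its period in $D^\circ$ and $h$ is nef on $X$, then $h$ is
ample on $X$.
\end{lem}

\begin{proof}
Let $X'\in\fM_h$ have the same period. The class $h$ belongs to the K\"ahler
cone of $X'$, which is open, and to the closure of the K\"ahler cone of $X$.
So the two cones meet, and $X=X'$ by Proposition \ref{prop-moduli}
(\ref{item-torelli}).
\end{proof}

\subsection{Two simultaneous resolutions}
Fix a wall $D_\delta$ and a very general point $p\in D_\delta$. The rational
classes orthogonal to $p$ are then spanned by $h$ and $\delta$, and $p$ lies
on no other wall. Every $a\in\Lambda_\RR$ decomposes as
\[
a \ = \ a_0+x_\delta(a)\,\delta, \qquad (a_0,\delta)=0, \qquad
x_\delta(a):=\frac{(a,\delta)}{(\delta,\delta)}.
\]
Let $\Delta\subset D$ be a small closed disk centered at $p$ and transversal
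to $D_\delta$, such that $\Delta^*:=\Delta\setminus\{p\}$ lies in $D^\circ$.
Holomorphic objects over $\Delta$ are understood to be defined over a slightly
larger open disk.

\begin{lem}
\label{lem-two-resolutions}
After shrinking $\Delta$, there are two lifts of $\Delta$ to $\fM$, such that
the pull-backs $\X_\pm\rightarrow\Delta$ of $\U$, with central fibers $X_\pm$,
have the following properties.
\begin{enumerate}
\item
\label{item-ample}
The class $h\pm s\delta$ is ample on $X_\pm$, for all small $s>0$.
\item
\label{item-free}
A positive multiple of $h$ is the class of a relatively base point free line
bundle on $\X_\pm$.
\item
\label{item-agree}
Both families restrict over $\Delta^*$ to the universal family over
$D^\circ$.
\item
\label{item-bimeromorphic}
The resulting isomorphism over $\Delta^*$ extends to a bimeromorphic map
$\X_+\dashrightarrow\X_-$, which is an isomorphism in codimension one.
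\end{enumerate}
\end{lem}

\begin{proof}
(\ref{item-ample})
Every $X\in\fM$ with period $p$ is projective, since $q(h)>0$
\cite{huybrechts}. The points of $\fM$ over $p$ correspond to the K\"ahler
type chambers of any one of them (\cite{markman-survey}, Theorem 5.16). Their
nef cones form a locally finite covering of the positive cone in the
N\'eron--Severi space. Indeed, the closed movable cone is a fundamental domain
for a discrete group of monodromy reflections (\cite{markman-survey}, section
6). Inside the positive cone it is a locally finite union of nef cones of
smooth birational models (\cite{hassett-tschinkel}, and \cite{BCHM},
Corollary 1.1.5). The N\'eron--Severi space is the plane spanned by $h$ and
$\delta$. We let $X_+$ and $X_-$ be the points whose nef cones are adjacent to
the ray of $h$, on its two sides. The local inverses of the period map at
$X_\pm$ provide the two lifts.

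(\ref{item-free})
The class $h$ is that of a line bundle $L_\pm$ on $\X_\pm$, which is nef and
big on $X_\pm$. A power of $L_\pm$ is base point free on $X_\pm$, and its
higher cohomology vanishes there. So its sections extend, and generate it
over a smaller disk.

(\ref{item-agree})
The class $h$ is nef on all fibers, by (\ref{item-free}). Lemma \ref{lem-nef}
shows that both lifts map $\Delta^*$ into $\fM_h$.

(\ref{item-bimeromorphic})
The Stein factorizations of the morphisms in (\ref{item-free}) yield spaces
$\Y_\pm$, projective over $\Delta$, and morphisms $\X_\pm\rightarrow\Y_\pm$,
which are isomorphisms over $\Delta^*$. The graphs of the isomorphisms of the
fibers form a section over $\Delta^*$ of a relative Hilbert scheme of
$\Y_+\times_\Delta\Y_-$, which is projective over $\Delta$. Each graph is an
isolated point in its fiber, since the manifolds have no non-zero vector
fields. The closure of the section is thus an irreducible component of the
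Hilbert scheme. Hence the closure of the total graph is analytic, and the map
is bimeromorphic.

Let $Z$ be a resolution of the graph of $\X_+\dashrightarrow\X_-$, and $Z_0$
its central fiber. The canonical bundles of $\X_\pm$ are trivial. Their
generators pull back to forms on $Z$, whose zero divisors $R_\pm$ are
supported exactly on the exceptional divisors of $Z\rightarrow\X_\pm$. The
ratio of the two forms is a meromorphic function on $\Delta$, so $R_+-R_-$ is
a multiple of $Z_0$. Both $R_+$ and $R_-$ are effective, and neither contains
all of $Z_0$. So $R_+=R_-$.
\end{proof}

The two families glue along their boundary to a smooth bundle over the
sphere. Set
\[
\kappa_\delta \ := \ \kappa(\X_+,\X_-) \ \in \ \Q.
\]

\subsection{The top intersection form of a flop}
A class in $\Q$ has at most one representative divisible by $x_\delta^2$,
since no non-zero element of $q^n\cdot H^*$ is divisible by $x_\delta^2$.
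Suppose that it has such a representative $\Phi$. We define its {\em order
along $\delta^\perp$} to be the order of vanishing at $x=0$ of the polynomial
$\Phi(h+x\delta)$. A class of finite order is non-zero.

The class $h$ is nef and big on $X_+$. It is not ample, since
$p\not\in D^\circ$. Let $\pi_+:X_+\rightarrow Y_+$ be the birational
contraction onto a normal variety which it defines. As $\pi_+$ is crepant,
the singular locus $\Sigma$ of $Y_+$ is exactly the set of points with a
positive dimensional fiber. In particular, $\Sigma$ is non-empty.

\begin{prop}
\label{prop-flop}
The class $\kappa_\delta$ has a representative divisible by $x_\delta^3$.
Its order along $\delta^\perp$ is $1+{\rm codim}(\Sigma)$. In particular,
$\kappa_\delta\neq 0$.
\end{prop}

We will use the negativity lemma repeatedly. Let $r$ be a proper modification
of normal complex spaces with smooth source, and let $E$ be an $r$-exceptional
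real divisor. If $E\cdot C\leq 0$ for all curves $C$ contracted by $r$, then
$E$ is effective. In particular, $E=0$ if all these numbers vanish. See
\cite{kollar-mori}, Lemma 3.39, whose proof by reduction to surfaces applies
also in the analytic category.

\begin{proof}
\underline{Step 1:} (A formula for $\kappa_\delta$).
Let $\Gamma$ be the normalization of the graph of $\X_+\dashrightarrow\X_-$.
Choose a projective resolution $r:Z\rightarrow\Gamma$, which is an isomorphism
over $\Delta^*$, and let $p_\pm:Z\rightarrow\X_\pm$ be the projections. The
components of the central fiber $Z_0$ are projective. One of them is the
common strict transform of $X_+$ and $X_-$, and it has multiplicity one. All
the others are exceptional for both $p_+$ and $p_-$.

Glue a copy of $\X_-$, with the orientation of the base reversed, to the
boundary of each of $\X_+$, $\X_-$, and $Z$. We get closed oriented manifolds
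$P_+$, $P_-$, and $\widehat{Z}$, and maps $p_\pm:\widehat{Z}\rightarrow P_\pm$
of degree one. By definition $\kappa_\delta=\kappa(P_+)$. The manifold $P_-$
folds onto $\X_-$. So every $a\in\Lambda_\RR$ has a lift $a'$ to $P_-$, linear
in $a$, with $(a')^{2n+1}=0$.

Let $\tilde{a}$ be a lift of $a$ to $P_+$. The class $p_+^*\tilde{a}-p_-^*a'$
vanishes on $\widehat{Z}\setminus Z_0$, which is homotopy equivalent to a
smooth fiber. It is thus a linear combination of the components of $Z_0$.
Adding a multiple of the fiber class to $\tilde{a}$, we arrange that it is the
class of an exceptional real divisor $E(a)$. We make these choices on a basis
and extend linearly. Then $\kappa_\delta$ is represented by
\begin{align*}
\Phi(a) \ &:= \ \int_{\widehat{Z}}
\left[(p_+^*\tilde{a})^{2n+1}-(p_-^*a')^{2n+1}\right]
\\
&= \ \sum_{l=0}^{2n}E(a)\cdot(p_+^*a)^l(p_-^*a)^{2n-l}.
\end{align*}
In the last sum $a$ is regarded as a class on $\X_\pm$, and the intersection
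numbers are computed on $Z$.

\underline{Step 2:} (The divisors $E(a)$).
If $a$ is orthogonal to $h$ and $\delta$, then $a$ has degree zero on all
curves in $X_+$ and $X_-$. So $E(a)=0$. The class $h$ is nef on $X_+$ and on
$X_-$. Hence $E(h)$ has non-positive degree on curves contracted by $p_+$,
and non-negative degree on curves contracted by $p_-$. So $E(h)=0$ as well.
Consequently, $p_+^*a_0=p_-^*a_0$ for every $a_0\in\delta^\perp$. We denote
this class on $Z$ again by $a_0$. Set
\[
A:=p_+^*\delta, \qquad B:=-p_-^*\delta, \qquad N:=-E(\delta).
\]
The class of $N$ on $Z$ is $-(A+B)$. For small $s>0$, the classes $h+sA$ and
$h+sB$ restrict to $Z_0$ as pull-backs of ample classes on $X_+$ and $X_-$
respectively. If a curve $C$ is contracted by $p_+$, then
$h\cdot C=A\cdot C=0$, and so $B\cdot C\geq 0$ and $N\cdot C\leq 0$. We
conclude that $N$ is effective. Furthermore,
\begin{equation}
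\label{eq-Phi}
\Phi(a_0+x\delta) \ = \
-x\sum_{l=0}^{2n}N\cdot(a_0+xA)^l(a_0-xB)^{2n-l}.
\end{equation}
The numbers $N\cdot a_0^{2n}$, $N\cdot a_0^{2n-1}A$, and $N\cdot a_0^{2n-1}B$
vanish, since $N$ is exceptional for both projections. Hence $\Phi$ is
divisible by $x_\delta^3$.

\underline{Step 3:} (The support of $N$).
Let $y\in\Sigma$. Choose a curve $C\subset Z_0$, which maps onto a curve in
$\pi_+^{-1}(y)$. Then $h\cdot C=0$, $A\cdot C>0$, and $B\cdot C\geq 0$. So
$N\cdot C<0$, and $C$ lies in the support of $N$. We see that $N\neq 0$ and
that the image of its support in $Y_+$ contains $\Sigma$.

Given a component $N_\alpha$ of $N$, let $d_\alpha$ be the dimension of its
image in $Y_+$. This is the numerical dimension of $h$ on $N_\alpha$. It is
therefore also the dimension of the image of $N_\alpha$ in the contraction of
$X_-$ defined by $h$. Set $d:=\max_\alpha d_\alpha$. We have
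\[
\dim\Sigma \ \leq \ d \ < \ 2n.
\]
The maximum is attained by a component which is not contracted by $r$.
Indeed, remove from $\Gamma$ the images of all the components of $N$ which
are not contracted. Over the remaining open set $N$ is $r$-exceptional and has
degree zero on all $r$-contracted curves, so it vanishes there. The image in
$\Gamma$ of every component is thus contained in that of a non-contracted one.

\underline{Step 4:} (Semi-smallness).
Projective symplectic resolutions are semi-small (\cite{kaledin}, Lemma
2.11). Applied to the contractions of $X_+$ and $X_-$, this gives
\[
2\dim p_\pm(N_\alpha) \ \leq \ 2n+d_\alpha.
\]
Consider a monomial $N_\alpha\cdot h^mA^iB^j$ with $m+i+j=2n$. It vanishes if
$m>d$. If $m=d$, it vanishes unless $d+i\leq\dim p_+(N_\alpha)$ and
$d+j\leq\dim p_-(N_\alpha)$. These two inequalities force
\begin{equation}
\label{eq-balanced}
i \ = \ j \ = \ n-d/2.
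\end{equation}

On the other hand, $2h+s(A+B)$ is the pull-back to $Z_0$ of an ample class on
$X_+\times X_-$, for small $s>0$, and
\[
s^{2n-d}\,N_\alpha\cdot h^d(A+B)^{2n-d} \ = \
N_\alpha\cdot h^d\bigl(2h+s(A+B)\bigr)^{2n-d}.
\]
The right hand side is non-negative. It is positive if $d_\alpha=d$ and
$N_\alpha$ is not contracted by $r$. Step 3 now shows that
$N\cdot h^d(A+B)^{2n-d}>0$. Comparing with (\ref{eq-balanced}), we find that
$k:=n-d/2$ is a positive integer and that
\[
N\cdot h^dA^kB^k \ > \ 0.
\]
In particular, some component has $d_\alpha=d$ and
$\dim p_+(N_\alpha)\geq d+k>d$. Its image in $Y_+$ lies in $\Sigma$. Hence
$d=\dim\Sigma$ and $2k={\rm codim}(\Sigma)$.

Set $a_0=h$ in (\ref{eq-Phi}). The terms with $m>d$ vanish, and only one
monomial with $m=d$ survives. The identity
$\sum_l\binom{l}{k}\binom{2n-l}{k}=\binom{2n+1}{2k+1}$ yields
\[
\Phi(h+x\delta) \ = \
(-1)^{k+1}\binom{2n+1}{2k+1}\left(N\cdot h^dA^kB^k\right)x^{2k+1}
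+O(x^{2k+2}).
\]
The leading coefficient is non-zero, and the proposition follows.
\end{proof}

For a $(-2)$-curve $C$ on a $K3$ surface we get $\Phi(a)=(a\cdot C)^3$, the
familiar change of the cubic form under an Atiyah flop.

\subsection{The invariant of a loop}

\begin{lem}
\label{lem-meridian}
Let $\phi$ be the symplectic monodromy of the universal family along
$\partial\Delta$. If $\pm x_\delta(a)>0$, then $\X_\pm$ is an $a$-filling of
$\phi$.
\end{lem}

\begin{proof}
By symmetry we may assume that $x_\delta(a)>0$. Let $X_t$ be the fiber of
$\X_+$ over $t\in\Delta$. Write $a=a_t^{1,1}+[\tau_t]$, where $a_t^{1,1}$ has
type $(1,1)$ and $\tau_t$ is the real part of a holomorphic two-form on $X_t$.
Both depend smoothly on $t$.

The class $h+sa_p^{1,1}$ on the central fiber belongs to the positive cone,
for small $s$. Its degree on curves is that of its orthogonal projection to
the N\'eron--Severi space. The projection is
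$(1+s\lambda)h+s\,x_\delta(a)\delta$, for some constant $\lambda$, and it is
ample for small $s>0$. So $h+sa_p^{1,1}$ is positive on all rational curves,
and is therefore a K\"ahler class \cite{boucksom}.

Fix one such $s$. The class $h+sa_t^{1,1}$ is K\"ahler for $t$ in a
neighborhood of $p$. It remains so for all smaller positive $s$, since $h$ is
nef on $X_t$. Outside this neighborhood $h$ itself is a K\"ahler class. By
compactness, there is an $\epsilon>0$, such that $h+\epsilon a_t^{1,1}$ is a
K\"ahler class for all $t\in\Delta$. Choose a smooth family $\theta_t$ of
K\"ahler forms in these classes, using a partition of unity on $\Delta$.

Lemma \ref{lem-two-resolutions} (\ref{item-free}) provides a smooth family
$\eta_t$ of closed semi-positive $(1,1)$-forms of class $h$. Using a partition
of unity again, we may assume that $\eta_t$ is the given K\"ahler form
$\omega_t$ for $t\in\partial\Delta$. For $0<s\leq\epsilon$ set
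\[
\omega^s_t \ := \
\left(1-\frac{s}{\epsilon}\right)\eta_t+\frac{s}{\epsilon}\,\theta_t+s\,\tau_t.
\]
This is a closed form of class $h+sa$. Its $(1,1)$-part is positive, so it
tames the complex structure and is symplectic. Over $\partial\Delta$ it
converges to $\omega_t$ as $s\rightarrow 0$.
\end{proof}

Parallel transport in $D^\circ$ is a symplectomorphism compatible with the
markings, and any two meridians of $D_\delta$ are conjugate. Lemmas
\ref{lem-homomorphism} and \ref{lem-meridian} thus show that $\kappa_\delta$
depends only on $\delta$, and not on $p$ or $\Delta$.

\begin{prop}
\label{prop-formula}
For every $\gamma\in\pi_1(D^\circ)$, the class $\rho(\gamma)$ is fragile and
\[
K_{\rho(\gamma)}(a,b) \ = \ \frac{1}{2}\sum_\delta\lk(\gamma,\delta)
\bigl(\sgn x_\delta(a)-\sgn x_\delta(b)\bigr)\kappa_\delta.
\]
The sum runs over the walls, and has finitely many non-zero terms.
\end{prop}

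\begin{proof}
For a meridian this is Lemma \ref{lem-meridian}. Meridians generate
$\pi_1(D^\circ)$, and both sides are additive in $\gamma$, by Lemma
\ref{lem-homomorphism}.
\end{proof}

Distinct walls define distinct hyperplanes $\delta^\perp$ of $\Lambda_\RR$.
Take $a$ and $b$ close to a general point of $\delta^\perp$, with
$x_\delta(a)>0>x_\delta(b)$. Then
\begin{equation}
\label{eq-jump}
K_{\rho(\gamma)}(a,b) \ = \ \lk(\gamma,\delta)\,\kappa_\delta.
\end{equation}
We call this value the {\em jump} of $K_{\rho(\gamma)}$ across $\delta^\perp$.
The jump across any other hyperplane is zero.

\begin{proof}[Proof of Theorem \ref{thm-global}]
The first statement holds, since $\rho(\gamma)$ is fragile. If $\rho(\gamma)$
is trivial, then $K_{\rho(\gamma)}=0$. All linking numbers of $\gamma$ then
vanish, by (\ref{eq-jump}) and Proposition \ref{prop-flop}. So $\gamma$ is
trivial in $H_1(D^\circ,\ZZ)$, which is the second statement.

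If a wall exists, then $h^\perp$ has signature $(2,b_2-3)$ with $b_2\geq 4$.
The set of walls is invariant under the polarized monodromy group, which is an
arithmetic subgroup of $O(h^\perp)$ (\cite{markman-survey}, Proposition 1.9).
By the Borel density theorem, this group has no finite orbit on the set of
lines in $h^\perp$. So there are infinitely many walls.
\end{proof}

%**********************************************************
\section{Smooth fillings via symplectic monodromy}
\label{sec-filling}
%**********************************************************
We turn to the proof of Theorem \ref{thm-filling}. The condition is necessary,
since a polarized family over $S$ is a symplectic fibration over $S$. Let
$\psi:\X\rightarrow U$ be a polarized family which satisfies it. In Steps 1
and 2 we assume that $S$ is a ball, so that the symplectic monodromy of $\psi$
is trivial.

\underline{Step 1:} (The periods avoid the walls).
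The local system $R^2\psi_*\ZZ$ is trivial. Choose a marking and let
$c:U\rightarrow\fM_h=D^\circ$ be the classifying map. Realize $D$ as a bounded
convex domain. Then $c$ extends holomorphically to $S$, by the Riemann
extension theorem. The extension takes its values in $D$, by the maximum
principle applied to supporting hyperplanes.

Suppose that $c(y)$ lies on a wall $D_\delta$, for some $y\in S$. Choose a
small holomorphic disk in $S$, centered at $y$, which meets $S\setminus U$
only at $y$. Let $\gamma$ be its boundary. Then $\lk(c\circ\gamma,\delta)>0$.
The families $\X$ and $c^*\U$ become isomorphic over a finite covering of $U$,
by Proposition \ref{prop-moduli} (\ref{item-universal}). Hence the universal
family has trivial symplectic monodromy along $(c\circ\gamma)^m$, for some
$m>0$. This contradicts Theorem \ref{thm-global}. So $c(S)\subset D^\circ$,
and $c^*\U$ is a polarized family over $S$.

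\underline{Step 2:} (The twist is trivial).
The finite group $\Aut_0$ acts on the fibers of $c^*\U$, and $\X$ is the twist
of the restriction of $c^*\U$ to $U$ by a homomorphism
$\chi:\pi_1(U)\rightarrow\Aut_0$. Choose the K\"ahler forms on the fibers of
$c^*\U$ to be $\Aut_0$-invariant. They induce K\"ahler forms on the fibers of
$\X$. The symplectic monodromies of the two families along a loop $\gamma$
differ by $\chi(\gamma)$, and both are trivial. So $\chi(\gamma)$ is
symplectically isotopic to the identity. It is Hamiltonian, since the fibers
are simply connected.

Atallah and Shelukhin proved that on a closed symplectic manifold with
$c_1=0$ the identity is the only Hamiltonian diffeomorphism of finite order
\cite{atallah-shelukhin}. Hence $\chi$ is trivial, and $c^*\U$ is an extension
of $\X$.

\underline{Step 3:} (Gluing).
Let $S$ be arbitrary. Every ball $V\subset S$ is simply connected, so the
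symplectic monodromy over $V\cap U$ is trivial. The family thus extends over
$V$. It remains to show that an isomorphism over $V\cap U$, between two
polarized families over a ball $V$, extends uniquely over $V$.

Choose markings compatible with the isomorphism. The two classifying maps to
$D^\circ$ agree on a dense set, hence on $V$. The isomorphisms of marked
fibers then form an $\Aut_0$-torsor over $V$, by Proposition
\ref{prop-moduli} (\ref{item-universal}). This torsor is trivial and $V\cap U$
is connected, so a section over $V\cap U$ extends uniquely. The local
extensions therefore glue. This completes the proof of Theorem
\ref{thm-filling}.
\hfill $\Box$

%**********************************************************
\section{Galois groups via symplectic monodromy}
\label{sec-galois}
%**********************************************************
Keep the notation of Theorem \ref{thm-galois}. Let $h\in H^2(X,\ZZ)$ be the
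pull-back of the given ample class on $Y$. Set $\Lambda:=H^2(X,\ZZ)$, let
$\fM$ be the component containing $X$, and let $p_0\in D$ be the period of
$X$. The class $h$ is nef and is not ample on $X$. So $p_0$ lies on at least
one wall, by Lemma \ref{lem-nef}. We first describe $G$ in terms of these
walls.

\begin{lem}
\label{lem-reflections}
The group $G$ is generated by the reflections in those classes $\delta$, for
which $D_\delta$ is a wall through $p_0$ and $\kappa_\delta$ has order $3$
along $\delta^\perp$.
\end{lem}

\begin{proof}
Identify $Def(X)$ with a neighborhood of $p_0$ in the period domain. Let
$t\in D$ be close to $p_0$ and let $\pi_t:X_t\rightarrow Y_{f(t)}$ be the
deformation of $\pi$. The class $h$ remains of type $(1,1)$, so the ample line
bundle on $Y$ deforms to $Y_{f(t)}$. Thus $\pi_t$ is the birational
contraction defined by $h$, and Theorem \ref{thm-NM} applies to it.

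The Kuranishi family of $Y$ is versal at $f(t)$, by openness of versality.
The spaces $Def(Y)$ and $Def(Y_{f(t)})$ are both smooth of dimension
$b_2(X)-2$. So the germ of $f$ at $t$ is the Galois cover associated to
$\pi_t$. Its Galois group is the stabilizer $G_t\subset G$.

Let $t$ be a very general point of a wall $D_\delta$ through $p_0$. The ray of
$h$ bounds the two-dimensional nef cone of $X_t$. After changing the sign of
$\delta$ if necessary, $X_t$ is the manifold $X_+$ of Lemma
\ref{lem-two-resolutions}. By Proposition \ref{prop-flop}, $\kappa_\delta$ has
order $3$, if and only if the singular locus of $Y_{f(t)}$ has codimension
$2$. By Theorem \ref{thm-NM}, this holds if and only if $G_t$ is non-trivial.
In that case $G_t$ is generated by the reflection in $\delta$, since the class
of an exceptional divisor of $\pi_t$ is orthogonal to $h$, hence proportional
to $\delta$. All the reflections in the statement thus belong to $G$.

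Conversely, let $e$ be the class of an exceptional prime divisor of $\pi$. It
is orthogonal to $h$ and $p_0$. For every $t\in D\cap e^\perp$ close to $p_0$,
the group $G_t$ contains the reflection in $e$. So $Y_{f(t)}$ is singular and
$h$ is not ample on $X_t$. Lemma \ref{lem-nef} shows that $D\cap e^\perp$ is a
wall. Its class has order $3$, by the previous paragraph. The reflections in
these classes $e$ generate $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-galois}]
Set $m:=|G|$. The classifying map $\Delta\rightarrow Def(Y)$ lifts to a map
$\Delta'\rightarrow Def(X)$, where $\Delta'\rightarrow\Delta$ is the cyclic
cover of degree $m$. We get a smooth family $\X'\rightarrow\Delta'$ with
central fiber $X$. Each of its other fibers maps by a crepant birational
morphism onto a smooth fiber of $\Y$, and is thus isomorphic to it. So
$\phi^m$ is the monodromy of $\X'$ over the punctured disk. Part
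(\ref{item-smooth}) follows.

The lift identifies the second cohomology of a smooth fiber with $\Lambda$.
Any other lift differs by an element of $G$, so $G$ is well defined as a group
acting on this cohomology.

The family $\X'$ is a pull-back of $\U$, since $\Delta'$ is simply connected.
Its period map $c:\Delta'\rightarrow D$ sends $0$ to $p_0$ and all other
points to $D^\circ$. Let $\gamma$ be the image of a small circle around $0$.
Then $\phi^m=\rho(\gamma)$. The number $\lk(\gamma,\delta)$ is positive if
$p_0\in D_\delta$, and is zero otherwise. So $\gamma$ has infinite order in
$H_1(D^\circ,\ZZ)$. Part (\ref{item-infinite}) now follows from Theorem
\ref{thm-global}.

By (\ref{eq-jump}), the hyperplanes across which $K_{\phi^m}$ has a non-zero
jump are exactly the $\delta^\perp$, for the walls through $p_0$. The jump is
a non-zero multiple of $\kappa_\delta$. Lemma \ref{lem-reflections} thus reads
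as follows: {\em $G$ is generated by the orthogonal reflections in the
hyperplanes across which $K_{\phi^m}$ jumps by a class of order $3$.} The same
holds with $m$ replaced by any positive multiple, and in particular by
$|G|\cdot|G'|$. This description involves only $K$, the class $h=[\omega]$,
and the form $q$ up to a scalar. Part (\ref{item-determines}) follows, by
Lemma \ref{lem-homomorphism}.
\end{proof}

The proof shows more. The class of $\phi$ determines the whole arrangement of
walls through $p_0$, including those which are not mirrors of $G$. For each of
them it determines the codimension of the singular locus of the very general
deformation of $Y$ along that wall.

%**********************************************************
\section{Examples}
\label{sec-examples}
%**********************************************************
\subsection{Deformations of Hilbert schemes}
\label{sec-hilbert}
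Let $\fM$ be of $K3^{[n]}$-type, $n\geq 2$. A Hilbert scheme in $\fM$ yields a
decomposition $\Lambda=\Lambda_{K3}\oplus\ZZ e$. Let $h$ be any class of
positive square. Its component in $\Lambda_{K3}$ is equivalent, under an
isometry of $\Lambda_{K3}$, to a vector in a hyperbolic plane. So $h$ is
orthogonal to some $\delta\in\Lambda_{K3}$ with $(\delta,\delta)=-2$. Deform
the $K3$ surface to one whose Picard group is generated by $\delta$. One of
$\pm\delta$ is then the class of a smooth rational curve. It is also the class
of the prime exceptional divisor of subschemes meeting that curve. Hence
$D_\delta$ is a wall.

We conclude that, for {\em every} polarized manifold $(X,\omega)$ of
$K3^{[n]}$-type, the kernel of
$\pi_0\Symp(X,\omega)\rightarrow\pi_0\Diff(X)$ contains a normal subgroup of
$\pi_0\Symp(X,\omega)$ whose abelianization has infinite rank, namely the
subgroup of fragile classes.

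\subsection{Lines on cubic fourfolds}
Consider a general pencil of cubic fourfolds near one of its nodal members.
The varieties of lines, with the Pl\"ucker polarization, form a smoothing of
the variety $Y$ of lines on the nodal cubic. The singular locus of $Y$ is a
$K3$ surface $S$, and $Y$ is obtained from $S^{[2]}$ by contracting an
irreducible divisor onto $S$ (\cite{hassett}, section 6.3). Here
$G=\ZZ/2\ZZ$. The square of the monodromy is smoothly isotopic to the
identity, while the monodromy has infinite order in $\pi_0\Symp$.

\subsection{Small contractions}
Let $\pi:X\rightarrow Y$ contract a Lagrangian $\PP^n$, $n\geq 2$, to a point.
The group $G$ is trivial and $f$ is an isomorphism, so the modular cover does
not detect the singularity. The smooth fibers of a projective smoothing of $Y$
form a differentiably trivial bundle, with no base change. The symplectic
monodromy nevertheless has infinite order, by Theorem \ref{thm-galois}. No
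finite base change of this polarized family admits a smooth polarized filling.

\end{document}
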